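\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\uX}{\underline{X}}
\newcommand{\uD}{\underline{D}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}

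\begin{document}

\title{A local-global principle for rational curves and $\A^1$-curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M22, Secondary 14H10, 14B12}

\begin{abstract}
We prove that genus zero curves through a very general point of a complex variety have no local-to-global obstructions to smoothing. The variety may be arbitrarily singular, the curve may have obstructed components, and tangency conditions may be imposed. As applications, we obtain a valuative criterion for moving a rational curve off the singular locus, and a Bend-and-Break theorem that preserves free log rational curves on every projective log smooth variety.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We work over $\CC$. Varieties are irreducible and quasi-projective. Their singularities are arbitrary unless we say otherwise.

\subsection{Obstructed curves}

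On a smooth variety, a rational curve through a very general point is free, and a tree of free curves can be smoothed \cite{KMM}, \cite[II.3, II.7]{Kollar}. Chen and Zhu \cite{CZ} extended this deformation theory to $\A^1$-curves. Their criterion for $\A^1$-connectedness comes from a degenerate log map which is built so that its obstruction group vanishes.

Many degenerate curves are not of our own choosing. A covering family of rational curves may be forced through the singular locus. A limit of free curves may have components that are not free. A limit of $\A^1$-curves may have components in the boundary. The usual remedies either restrict the singularities, for instance to quotients of local complete intersections \cite{Kollar-bug}, or change the curve by attaching many teeth \cite{KMM,GHS}.

Recent progress on open and singular varieties has had to work around this difficulty. Chen and Tseng \cite{CT} proved the log Bend-and-Break conjecture of Keel and McKernan \cite[1.11]{KM} by using weighted jets in place of degenerate curves. Xu \cite{Xu} combined their theorem with the minimal model program to find free curves in the smooth locus of any klt Fano variety; see \cite{JLR} for earlier cases. These are existence theorems. Here we ask when a \emph{given} curve can be deformed.

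\begin{definition}\label{def:smoothing}
Let $V$ be a variety and $Z\subsetneq V$ a closed subset. Let $f:C\to V$ be a morphism from a genus zero prestable curve, possibly with markings.
\begin{enumerate}
\item A \emph{$Z$-smoothing} of $f$ is a deformation over $\CC[[s]]$ whose generic fiber has smooth source and meets $Z$ only at the markings. When $Z=\emptyset$ we call it a \emph{smoothing}.
\item An irreducible component of $C$ is \emph{general} if its image contains a very general point of $V$.
\item The \emph{special locus} $\Gamma(f)\subset C$ is the union of the non-general components, the nodes, the markings, and $f^{-1}(Z)$.
\end{enumerate}
\end{definition}

\subsection{Main result and curves on singular varieties}

\begin{thm}\label{thm:main}
In the situation of Definition \ref{def:smoothing}, suppose that $f(C)$ contains a very general point of $V$. Then $f$ has a $Z$-smoothing if and only if its formal germ along each connected component of $\Gamma(f)$ has one.

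If $Z$ is the boundary of a log smooth variety, the global $Z$-smoothing can be chosen with the same contact orders as the given local ones.
\end{thm}

\begin{remark}
Very general points and smoothings of germs are defined in Sections \ref{ss:general} and \ref{ss:deformations}. The theorem assumes no positivity of $V$ or of $f$. In particular, the general components need not be very free, so their jets at the special locus need not move independently.
\end{remark}

Theorem \ref{thm:main} is proved in Section \ref{ss:proof-main}. When $C=\PP^1$ the local condition depends on very little. Let $\kk\subset\CC$ be a countable algebraically closed field over which $V$ and $Z$ are defined. If $f$ passes through a very general point, each $p\in\PP^1$ gives a valuation $v_{f,p}(\varphi)=\ord_p(\varphi\circ f)$ of $\kk(V)$.

\begin{thm}[See Section \ref{sec:singular}]\label{thm:valuative}
There is a set of valuations of $\kk(V)$, depending only on $(V,Z)$, with the following property. A morphism $f:\PP^1\to V$ through a very general point deforms to a morphism $\PP^1\to V\smallsetminus Z$ if and only if $v_{f,p}$ belongs to this set for every $p\in f^{-1}(Z)$.
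\end{thm}

For stable maps, we can also control the irreducible component of the moduli space.

\begin{thm}\label{thm:independent}
Let $V$ be projective, and let $M$ be an irreducible component of $\overline{M}_{0,0}(V,\beta)$ whose general member has smooth source. Suppose that $[f]\in M$ passes through a very general point, and take $Z=\emptyset$.
\begin{enumerate}
\item Let $\Gamma$ be a union of connected components of $\Gamma(f)$. Then $f$ has a deformation inside $M$ which keeps the nodes on $\Gamma$ and smooths all other nodes.
\item If $V$ is smooth and two general components of $f$ meet, then $M$ contains a union of two free rational curves.
\end{enumerate}
\end{thm}

\subsection{Movable Bend-and-Break}

Let $X$ be a log smooth variety, and let $X^\circ$ be the locus where its log structure is trivial. Following \cite{CZ}, a \emph{log rational curve} is a non-constant map $f:\PP^1\to\uX$ with $f(\A^1)\subset X^\circ$. It is an \emph{$\A^1$-curve} if $f(\infty)\notin X^\circ$, and a \emph{$\PP^1$-curve} otherwise. It is \emph{free} if the pull-back of the log tangent bundle $T_X$ is globally generated.

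Mori's Bend-and-Break \cite{Mori} degenerates such a curve, but the pieces may meet the boundary many times. We show that one can keep a free log rational curve and move everything else to infinity.

\begin{thm}\label{thm:break}
Let $X$ be a projective log smooth variety of dimension $n$, and let $f$ be a free log rational curve on $X$. Put $\nu=n$ if $f$ is an $\A^1$-curve, and $\nu=n+1$ otherwise. Suppose $-K_X\cdot f>\nu$. Then $f$ deforms through log rational curves to a stable map with source $C'\cup\Gamma$, such that
\begin{enumerate}
\item the restriction to $C'$ is a free log rational curve;
\item $\Gamma$ is a non-contracted tree, attached to $C'$ at $\infty$;
\item $-K_X\cdot\Gamma\le\nu$.
\end{enumerate}
\end{thm}

The proof is given in Section \ref{sec:break}. The bounds are sharp for $\A^n$ and $\PP^n$. There are two close precedents. Keel and McKernan \cite{KM} and Chen and Zhu \cite[Proposition 6.4]{CZ} find log rational curves of degree at most $\nu$ when $-K_X$ is positive on all curves meeting $X^\circ$. Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT} break free curves of large degree on Fano threefolds into two free curves, and conjecture the same for all Fano manifolds. Theorem \ref{thm:break} assumes nothing about $K_X$ away from the given curve. In this generality one cannot ask that $\Gamma$ be free, see Example \ref{ex:unbreakable}.

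\subsection{The patching method}

Two deformations of $f$ over overlapping pieces of $C$ usually disagree on the overlap. The idea is to forget that they are $\CC$-schemes, and to remember only their maps to the $\kk$-variety $V_\kk$. On a general component, $f$ is generically a separable field extension of $\kk(V)$. Hence the two deformations become isomorphic on the overlap, and can be glued as $\kk$-schemes. Since $H^1(C,\cO_C)=0$, the glued scheme has a new field of constants isomorphic to $\CC$. With this field of constants it is a deformation of $f$ in the usual sense.

The ingredients are classical. We use Cohen's theorem on coefficient fields, and formal gluing in the spirit of \cite{BL}. Local deformations of a single branch are the wedges of the Nash problem \cite{Reguera}, and their versal spaces are studied in \cite{GK,Drinfeld}. For flag varieties, independence of the degenerations at different points is part of the factorization property of Zastava spaces \cite{FM}. The rescaling of polynomial curves in Section \ref{sec:break} is used in a similar way in \cite{JL}.

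\subsection{What is not proved}

We do not settle the larger question of whether $\A^1$-connected varieties are dominated by affine spaces. We also do not solve the local smoothing problem to which Theorem \ref{thm:main} reduces the global one. Theorem \ref{thm:independent} reduces the conjecture of \cite{BLRT} to finding a limit with two adjacent general components, but we do not construct such a limit. Positive characteristic is not treated.

\subsection{Notations}

The underlying scheme of a log scheme $X$ is denoted by $\uX$, and its boundary by $\uD=\uX\smallsetminus X^\circ$. We write $K_X$ for the log canonical class.

We put $\Lambda=\CC[[s]]$, where $s=(s_1,\dots,s_m)$ is a finite set of variables. Write $\fm=(s_1,\dots,s_m)$ and $\Lambda_N=\Lambda/\fm^{N+1}$. The symbol $\gr$ refers to the $\fm$-adic filtration.

\section{Basic definitions}

\subsection{Very general points}\label{ss:general}

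Fix a countable algebraically closed field $\kk\subset\CC$ over which $(V,Z)$, or $X$, is defined. Write $V_\kk$ for the model over $\kk$. A point of $V$ is \emph{very general} if it lies in no proper closed subset defined over $\kk$. Thus a component of $C$ is general exactly when its generic point maps to the generic point of $V_\kk$. A component contracted to a very general point is general.

For a $\CC$-scheme $S$, a $\CC$-morphism $S\to V$ is the same as a $\kk$-morphism $S\to V_\kk$. We use this identification throughout.

\begin{lemma}\label{lem:cohen}
Let $L\subset K$ be fields of characteristic zero. Let $B$ be a complete Noetherian local $L$-algebra and $J\subsetneq B$ an ideal. Then every $L$-homomorphism $K\to B/J$ lifts to $B$. In particular, $B$ has a coefficient field containing $L$.
\end{lemma}

\begin{proof}
A separable field extension is formally smooth \cite[Theorem 26.9]{Matsumura}. Lift successively to $B/J^r$, and pass to the limit.
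\end{proof}

\subsection{Deformations of germs}\label{ss:deformations}

Let $Y$ be either an open subset of $C$, or the formal completion of $C$ along a closed subset.

\begin{definition}
A \emph{deformation of $f|_Y$ over $\Lambda$} is a compatible system of sheaves $\cA_N$ of flat $\Lambda_N$-algebras on $Y$, with $\cA_0=\cO_Y$, together with compatible morphisms $(Y,\cA_N)\to V$ extending $f$.
\end{definition}

By the local criterion for flatness, the flatness of $\cA_N$ means that
\[
\gr\cA_N=\cO_Y[s]/\fm^{N+1}.
\]
For a closed point $c\in Y$, put $\widehat{\cA}_c=\varprojlim_N\widehat{\cA}_{N,c}$. This is a flat deformation of $\widehat{\cO}_{C,c}$, equipped with a morphism $\spec\widehat{\cA}_c\to V$. It has the form $\Lambda[[w]]$ at a smooth point, and $\Lambda[[u,v]]/(uv-\phi)$ with $\phi\in\fm$ at a node.

\begin{definition}\label{def:local-smoothing}
A deformation of $f|_Y$ in one variable $s$ is a \emph{$Z$-smoothing} if the following hold at every closed point $c\in Y$:
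\begin{enumerate}
\item if $c$ is a node, its equation can be written as $uv=s^a$ with $a\ge1$;
\item if $c$ is not a marking, the preimage of $Z$ in $\spec\widehat{\cA}_c$ lies in $\{s=0\}$;
\item if $c$ is a marking, this preimage lies in $\{sw=0\}$, where $w$ is a chosen element such that $(s,w)$ is the maximal ideal.
\end{enumerate}
\end{definition}

For $Y=C$ this agrees with Definition \ref{def:smoothing}. Indeed, by the Grothendieck existence theorem \cite[III 5.4.1, 5.4.5]{EGA}, a formal deformation of $f$ comes from a projective family $\cC\to\spec\Lambda$ with a morphism to $V$. Every point of $\cC$ lies in the image of some $\spec\widehat{\cO}_{\cC,c}$, and $\{w=0\}$ is a section through the marking.

\subsection{Log rational curves}

Let $X$ be a projective log smooth variety. Denote by $\PP^1_\infty$ the log scheme associated to $(\PP^1,\infty)$. Let $T$ be smooth, and let $T\times\PP^1\to\uX$ be a morphism sending $T\times\A^1$ into $X^\circ$. Functions invertible on $X^\circ$ pull back to functions invertible on $T\times\A^1$. Hence this morphism lifts uniquely to a log morphism $T\times\PP^1_\infty\to X$, as in \cite[Section 2.3]{CZ}. In particular, a tangent vector to $T$ at a member $f$ gives a section of $f^*T_X$.

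\begin{lemma}\label{lem:free}
Let $x\in X^\circ$ be very general, and consider log rational curves $f$ with $f(0)=x$ and $-K_X\cdot f=e$.
\begin{enumerate}
\item Every such curve is free.
\item A family of pairwise distinct such maps has dimension at most $e$.
\item Every such map lies in an irreducible family of such maps of dimension $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Spread $f$ out to a family of log rational curves over a smooth $\kk$-variety $T$, so that $f$ lies over the generic point of $T$. Evaluation at $0$ dominates $X^\circ$, hence is smooth at $f$. Thus $f^*T_X$ is generated by global sections at $0$. Since vector bundles on $\PP^1$ split, this proves (1).

It follows that $f^*T_X(-1)$ has $h^0=e$ and $h^1=0$. The tangent space at a general member of a family as in (2) injects into $H^0(f^*T_X(-1))$. This proves (2). By log deformation theory \cite[Section 2.2]{CZ}, the vanishing of $H^1$ gives (3).
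\end{proof}

\section{The patching construction}

\subsection{Patching two deformations}

\begin{hyp}\label{hyp}
Let $f:C\to V$ be a morphism from a genus zero prestable curve. Let $\Gamma\subsetneq C$ be a closed subset, $U=C\smallsetminus\Gamma$, and $\widehat C$ the completion of $C$ along $\Gamma$. An \emph{outgoing branch} is a formal branch of $C$ at a point of $\Gamma$ which is not contained in $\Gamma$. We assume that
\begin{enumerate}
\item every outgoing branch lies on a general component of $C$;
\item $\cA$ is a deformation of $f|_U$ over $\Lambda$;
\item $\cB$ is a deformation of $f|_{\widehat C}$ over $\Lambda$.
\end{enumerate}
We also fix a formal section $\sigma$ of $\cA$ over $\Lambda$ through a smooth point of $U$.
\end{hyp}

No compatibility between $\cA$ and $\cB$ is required.

\begin{proposition}\label{prop:patch}
Assume Hypothesis \ref{hyp}. There is a deformation $G:\cC\to V$ of $f$ over $\spec\Lambda$ with the following properties.
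\begin{enumerate}
\item For each closed point $c\in C$ there is a $\kk[s]$-linear isomorphism
\[
\widehat{\cO}_{\cC,c}\cong\widehat{\cA}_c\quad\text{if }c\in U,
\qquad
\widehat{\cO}_{\cC,c}\cong\widehat{\cB}_c\quad\text{if }c\in\Gamma.
\]
It is the identity modulo $\fm$, and commutes with the morphisms to $V_\kk$.
\item The section $\sigma$ induces a section of $\cC$, which defines the same $\Lambda$-point of $V$.
\item Suppose that $m=2$, and that modulo $s_1-s_2$ both $\cA$ and $\cB$ are restrictions of a deformation $F$ of $f$. Then $G$ can be chosen to restrict to $F$ over $\{s_1=s_2\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct $\cC$ as a formal scheme over $\kk[[s]]$, and then give it a structure over $\Lambda$.

\medskip\noindent
{\bf Step 1. Identify the deformations on the outgoing branches.}
Let $b$ be an outgoing branch at $p\in\Gamma$. Let $\eta$ be the generic point of the component containing $b$. Write $K$ for the residue field of $\eta$, and $K_b\cong\CC((t))$ for its completion at $p$. Put $E_{b,N}=\cA_{N,\eta}$, and let $B_{b,N}$ be the localization of $\widehat{\cB}_{N,p}$ at the minimal prime $b$. By flatness, the limits
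\[
E_b=\varprojlim E_{b,N},\qquad B_b=\varprojlim B_{b,N}
\]
are complete Noetherian local rings with $\gr E_b=K[s]$ and $\gr B_b=K_b[s]$.

Since $\eta$ maps to the generic point of $V_\kk$, the two morphisms to $V_\kk$ make $E_b$ and $B_b$ into $\kk(V)$-algebras. By Lemma \ref{lem:cohen}, we may write $E_b=K[[s]]$, where the coefficient field $K$ contains the image of $\kk(V)$. By the same lemma, the inclusion $K\subset K_b$ lifts to a $\kk(V)$-homomorphism $K\to B_b$. Sending each $s_i$ to $s_i$, we obtain a $\kk(V)[s]$-homomorphism
\[
\alpha_b:E_b\longrightarrow B_b
\]
which reduces to $K\subset K_b$. In general $\alpha_b$ is not $\CC$-linear.

In the situation of (3), the deformation $F$ supplies a natural map
\[
E_b/(s_1-s_2)\longrightarrow B_b/(s_1-s_2).
\]
We apply Lemma \ref{lem:cohen} with $J=(s_1-s_2)$, and choose $\alpha_b$ to lift this map.

\medskip\noindent
{\bf Step 2. Glue over $\kk$.}
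Let $j:U\to C$ and $i:\Gamma\to C$ be the inclusions. View $K_b$ and $B_{b,N}$ as skyscraper sheaves at the center of $b$. There is an exact sequence
\begin{equation}\label{eq:glue}
0\to\cO_C\to j_*\cO_U\oplus i_*\cO_{\widehat C}\to\bigoplus_bK_b\to0,
\end{equation}
where the second map is the difference of the restrictions. Exactness only needs checking at the centers of the outgoing branches. At a smooth point $p$ it says that
\[
K\cap\widehat{\cO}_{C,p}=\cO_{C,p},\qquad K+\widehat{\cO}_{C,p}=K_b.
\]
At a node, apply this to each outgoing branch, and use that a function is a pair of functions with the same value at the node.

Define a sheaf of $\kk[s]$-algebras on $C$ by
\[
\cO_N=\bigl\{(a,a')\in j_*\cA_N\times i_*\cB_N\ \bigm|\ \alpha_b(a)=a'\text{ in }B_{b,N}\text{ for all }b\bigr\}.
\]
It is the kernel of a filtered map $j_*\cA_N\oplus i_*\cB_N\to\bigoplus_bB_{b,N}$. As $j$ is affine, the associated graded map is the surjection in \eqref{eq:glue} tensored with $\kk[s]/\fm^{N+1}$. Therefore
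\begin{equation}\label{eq:graded}
\gr\cO_N=\cO_C[s]/\fm^{N+1},\qquad \cO_N/\fm^N\cO_N=\cO_{N-1}.
\end{equation}
A nilpotent extension of a scheme with quasi-coherent graded pieces is a scheme \cite[I 5.1.9]{EGA}. Thus $\cC_N=(C,\cO_N)$ is a Noetherian scheme. Since each $\alpha_b$ is $\kk(V)$-linear, the two morphisms to $V_\kk$ glue to a morphism $\cC_N\to V_\kk$.

Over $U$ we have $\cO_N=\cA_N$. At $c\in\Gamma$, the projection $\cO_{N,c}\to\cB_{N,c}$ induces an isomorphism of completions, because it does so on each graded piece.

\medskip\noindent
{\bf Step 3. Recover the field of constants.}
We have $H^0(C,\cO_C)=\CC$ and $H^1(C,\cO_C)=0$. By \eqref{eq:graded}, the filtered ring $H^0(C,\cO_N)$ has associated graded ring $\CC[s]/\fm^{N+1}$. Hence restriction to $\sigma$ is an isomorphism
\[
\sigma^*:H^0(C,\cO_N)\longrightarrow\Lambda_N.
\]
Use its inverse to make $\cC_N$ a $\Lambda_N$-scheme. This extends the $\kk[s]$-structure, and gives the original $\CC$-structure on $C$.

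By \eqref{eq:graded}, the $\cC_N$ form a compatible system of flat deformations of $C$. Their morphisms to $V_\kk$ now define $\CC$-morphisms to $V$ extending $f$. Algebraizing, we obtain $G:\cC\to V$. Property (1) follows from Step 2. Property (2) follows from the definition of the $\Lambda$-structure.

For (3), the projections from $\cO_N$ induce a map from $\cO_N/(s_1-s_2)$ to the sheaf obtained by gluing the two restrictions of $F$ with the natural maps. The structure sheaf of the $N$-th truncation of $F$ maps to this sheaf as well. Both maps are isomorphisms on graded pieces, hence isomorphisms. The two structures over $\Lambda/(s_1-s_2)$ agree, since each is inverse to $\sigma^*$.
\end{proof}

Although the isomorphisms in Proposition \ref{prop:patch}(1) are not $\CC$-linear, they retain the information that we need.

\begin{lemma}\label{lem:retain}
The isomorphisms in Proposition \ref{prop:patch}(1) preserve
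\begin{enumerate}
\item the preimage of each closed subset of $V$ defined over $\kk$;
\item the equation of a node, if it is of the form $uv=s_i^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement holds because the isomorphisms commute with the maps to $V_\kk$. For the second, transport $u$ and $v$ to $\widehat{\cO}_{\cC,c}$. They still satisfy $uv=s_i^a$. We obtain a homomorphism
\[
\Lambda[[u,v]]/(uv-s_i^a)\longrightarrow\widehat{\cO}_{\cC,c}
\]
for the new $\Lambda$-structure. Both rings are complete and flat over $\Lambda$, and the map is an isomorphism modulo $\fm$. So it is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof-main}

A global $Z$-smoothing restricts to local ones. Conversely, take $\Gamma=\Gamma(f)$. This is a proper closed subset of $C$, and it contains every non-general component. Thus Hypothesis \ref{hyp}(1) holds. Let $\cB$ be the disjoint union of the given local smoothings. Let $\cA$ be the trivial deformation of $f|_U$. It is a $Z$-smoothing, since $U$ is smooth and $f(U)\cap Z=\emptyset$.

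Apply Proposition \ref{prop:patch}, and transport the chosen element $w$ at each marking. By Lemma \ref{lem:retain}, the deformation $G$ satisfies Definition \ref{def:local-smoothing} at every closed point of $C$. Hence it is a $Z$-smoothing.

Finally, the contact order at a marking records the orders along $\{w=0\}$ of the pull-backs of the monomials in an \'etale local chart. Such a chart can be chosen over $\kk$. These orders are therefore preserved by Proposition \ref{prop:patch}(1). \qed

\begin{corollary}\label{cor:prune}
Suppose $f:C\to V$ has a smoothing. Let $C'\subset C$ be a connected subcurve. Assume that each point where $C'$ meets the rest of $C$ lies on a general component of $C'$. Then $f|_{C'}$ has a smoothing.
\end{corollary}

\begin{proof}
We may assume $C'\ne C$, so that $C'$ has a general component. Take $Z=\emptyset$ and no markings. Each connected component of $\Gamma(f|_{C'})$ is a connected component of $\Gamma(f)$, and the two maps have the same germ along it. Apply Theorem \ref{thm:main}.
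\end{proof}

\subsection{Splitting a degeneration}

We next patch a smoothing with a second copy of itself.

\begin{proposition}\label{prop:split}
Let $F$ be a smoothing of $f$ over $\CC[[s]]$, and suppose that $\Gamma$ satisfies Hypothesis \ref{hyp}(1). There is a deformation $G$ of $f$ over $\CC[[s_1,s_2]]$ such that
\begin{enumerate}
\item $G$ restricts to $F$ over $\{s_1=s_2\}$;
\item the generic fiber of $G$ has smooth source;
\item over the generic point of $\{s_2=0\}$, the nodes on $\Gamma$ persist and all other nodes are smoothed.
\end{enumerate}
In the sense of Proposition \ref{prop:patch}(1), $G$ is locally isomorphic to the pull-back of $F$ by $s=s_1$ on $U$, and to its pull-back by $s=s_2$ along $\Gamma$.
\end{proposition}

\begin{proof}
Take these two pull-backs for $\cA$ and $\cB$, and use Proposition \ref{prop:patch}(3). By Lemma \ref{lem:retain}, a node in $U$ has equation $uv=s_1^a$, and a node in $\Gamma$ has equation $uv=s_2^a$.
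\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:independent}]
Choose a smoothing $F$ of $f$ whose generic fiber lies on $M$ and on no other irreducible component. The outgoing branches of $\Gamma$ lie on general components, so Proposition \ref{prop:split} applies. The base of $G$ is irreducible and contains the diagonal. Hence it maps into $M$. Restricting $G$ to $\{s_2=0\}$ proves (1).

A node joining two general components is an isolated point of $\Gamma(f)$. Take it for $\Gamma$. By (1), $f$ deforms inside $M$ to a stable map with exactly two components. Neither is contracted, by stability. The closure of each contains a general component of $f$, so the generic point of each maps to the generic point of $V_\kk$. The argument of Lemma \ref{lem:free}(1) shows that both are free. Being a union of two free curves is a constructible condition, so it also holds at a complex point of $M$.
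\end{proof}

\section{Curves on singular varieties}\label{sec:singular}

\subsection{Arcs and their valuations}

\begin{definition}
An arc $\gamma:\spec\CC[[t]]\to V$ \emph{moves off $Z$} if it extends to a morphism $\spec\CC[[t,s]]\to V$ under which the preimage of $Z$ lies in $\{s=0\}$. The arc is \emph{general} if its generic point maps to the generic point of $V_\kk$. A general arc defines a valuation $v_\gamma=\ord_t\circ\gamma^*$ of $\kk(V)$.
\end{definition}

We do not normalize $v_\gamma$, so its value group may be a proper subgroup of $\mathbb Z$.

\begin{lemma}\label{lem:arcs}
Let $\gamma_1,\gamma_2$ be general arcs with the same non-trivial valuation $v$. There is a $\kk$-automorphism $\theta$ of $\spec\CC[[t]]$ such that $\gamma_2=\gamma_1\circ\theta$ as morphisms to $V_\kk$. In particular, $\gamma_1$ moves off $Z$ if and only if $\gamma_2$ does.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cohen}, the completion of the valuation ring of $v$ can be written as $\kappa[[z]]$ with $\kk\subset\kappa$. The field $\kappa$ is countable. Each $\gamma_i$ factors through a local homomorphism $\kappa[[z]]\to\CC[[t]]$.

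Again by Lemma \ref{lem:cohen}, choose a coefficient field $K_i\subset\CC[[t]]$ containing the image of $\kappa$. The image of $z$ has order $v(z)$, so it equals $u_i^{v(z)}$ for some uniformizer $u_i$. Then $\CC[[t]]=K_i[[u_i]]$. The fields $K_1$ and $K_2$ are algebraically closed, and their transcendence degree over $\kappa$ is the continuum. Hence they are isomorphic over $\kappa$. Extend such an isomorphism by $u_1\mapsto u_2$ to obtain $\theta$.

Extend $\theta$ to $\CC[[t]][[s]]$ by fixing $s$. If $F$ moves $\gamma_1$ off $Z$, then $F\circ\theta$ is a $\kk$-morphism to $V_\kk$. The corresponding $\CC$-morphism to $V$ moves $\gamma_2$ off $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:valuative}]
Take the set of valuations of general arcs which are centered on $Z$ and move off $Z$. For $f:\PP^1\to V$ without markings, the special locus is the finite set $f^{-1}(Z)$. By Theorem \ref{thm:main}, $f$ deforms into $V\smallsetminus Z$ exactly when its arc at each of these points moves off $Z$. By Lemma \ref{lem:arcs}, this happens exactly when each $v_{f,p}$ belongs to the chosen set.
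\end{proof}

\subsection{Necessity of the hypotheses}

Both the very general point and the genus zero assumption are needed.

\begin{example}
Let $V$ be a del Pezzo surface of degree one. Any arc on $V$ moves off any given point.
\begin{enumerate}
\item Let $Z$ be a point on a $(-1)$-curve. This rational curve is rigid, so it does not deform into $V\smallsetminus Z$.
\item Let $Z$ be the base point of $|-K_V|$. The anticanonical curve through a very general point is smooth of genus one. Each of its deformations is anticanonical, and so contains $Z$.
\end{enumerate}
\end{example}

\section{Movable Bend-and-Break}\label{sec:break}

\subsection{Proof of Theorem \ref{thm:break}}

Write $e=-K_X\cdot f$. Since $f$ is free, we may deform it so that $x=f(0)$ is very general. Fix an embedding $\uX\subset\PP^r$ and a lift $\hat x\in\CC^{r+1}$ of $x$. Let $h$ be the degree of $f$ in $\PP^r$.

\medskip\noindent
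{\bf Step 1. A cone of polynomial curves.}
Let $P$ be the affine space of tuples $g=(g_0,\dots,g_r)$ of polynomials in $t$ of degree at most $h$, with $g(0)=\hat x$. Let $\ell:P\to\CC^{r+1}$ be the coefficient of $t^h$. Denote by $A\subset P$ the constructible set of non-constant tuples which have no common zero and define a map $\A^1\to X^\circ$. Its points are the log rational curves of degree at most $h$ in $\PP^r$ sending $0$ to $x$. Those of degree exactly $h$ form $A_h=A\smallsetminus\ell^{-1}(0)$.

By Lemma \ref{lem:free}, the curve $f$ lies in an irreducible family of dimension $e$, whose closure $Q$ is an irreducible component of $\overline{A_h}$. The action $g(t)\mapsto g(\lambda t)$ of $\CC^*$ preserves $Q$. Letting $\lambda\to0$, we see that $Q$ contains the constant tuple $\hat x$. Thus $Q\cap\ell^{-1}(0)$ is not empty.

For $g\in A_h$, the vector $\ell(g)$ represents the image of $\infty$. Hence $\ell(Q)$ lies in the affine cone over $\uD$ if $f$ is an $\A^1$-curve, and in the affine cone over $\uX$ otherwise. In both cases $\dim\ell(Q)\le\nu$. Fix an irreducible component $W$ of $Q\cap\ell^{-1}(0)$. Then
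\begin{equation}\label{eq:dimW}
\dim W\ge e-\nu>0.
\end{equation}
We will show that $A\cap W$ is dense in $W$. A priori, all tuples in $W$ could have common zeros, and the corresponding curves could meet $\uD$ at these zeros.

\medskip\noindent
{\bf Step 2. The stable limit.}
Recall the contraction morphism \cite[Lemma 2.6]{LLY}
\[
\rho:\overline{M}_{0,0}\bigl(\PP^1\times\PP^r,(1,h)\bigr)\longrightarrow
\PP\bigl(H^0(\PP^1,\cO(h))^{r+1}\bigr).
\]
A stable map on the left has one horizontal component, with trees attached over finitely many points of $\PP^1$. The morphism $\rho$ takes the tuple defining the horizontal component, and multiplies it by a form vanishing at each of these points to order the degree of the tree. We view $P$ as a locally closed subset of the target of $\rho$.

Let $g\in W$ be different from $\hat x$, and lie on no other component of $Q\cap\ell^{-1}(0)$. Its degree $h'$ satisfies $0<h'<h$. Choose an arc in $Q$ centered at $g$, whose generic point lies in $A_h$ and on no other component of $\overline{A_h}$. After base change, the graphs extend to a family $F$ of stable maps to
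\[
V:=\PP^1\times\uX
\]
over $\CC[[s]]$. Let $C$ be its central fiber, $C_0$ the horizontal component, and $\Gamma$ the tree over $\infty$. The tree $\Gamma$ has degree $h-h'$. There is no tree over $0$, and $F$ maps the section $\{t=0\}$ to the constant point $(0,x)$.

The component $C_0$ is general in $V$. Indeed, the closure of its image in $V_\kk$ is irreducible and dominates $\PP^1$. Its fiber over $0$ contains $x$, hence has dimension $n$. So the closure has dimension $n+1$.

The generic fiber of $F$ meets $\PP^1\times\uD$ only over $t=\infty$, and the image of $C_0$ is not contained in $\PP^1\times\uD$. Therefore
\begin{equation}\label{eq:boundary}
F^{-1}(\PP^1\times\uD)\subset
\begin{cases}
\{s=0\}&\text{near each point of }C\smallsetminus\Gamma,\\
\{t=\infty\}&\text{near each point of }\Gamma.
\end{cases}
\end{equation}

\medskip\noindent
{\bf Step 3. Smooth everything at finite distance.}
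The only outgoing branch of $\Gamma$ lies on $C_0$. Apply Proposition \ref{prop:split}, using $\{t=0\}$ for the section $\sigma$. We obtain a deformation $G$ over $\CC[[s_1,s_2]]$. By Proposition \ref{prop:patch}(2), it still sends a section to $(0,x)$. By \eqref{eq:boundary} and Lemma \ref{lem:retain},
\begin{equation}\label{eq:boundaryG}
G^{-1}(\PP^1\times\uD)\subset\{s_1=0\}\cup\{t=\infty\}.
\end{equation}
Composing with $\rho$ gives a morphism
\[
\psi:\spec\CC[[s_1,s_2]]\longrightarrow P
\]
which sends the closed point to $g$.

The generic fiber of $G$ has smooth source. By \eqref{eq:boundaryG}, it is the graph of a log rational curve. Hence $\psi$ factors through an irreducible component of $\overline{A_h}$. This component is $Q$, because $G$ restricts to $F$ on the diagonal.

Now let $\xi$ be the generic point of $\{s_2=0\}$. The source of $G_\xi$ consists of a smooth horizontal component and a deformation of $\Gamma$. By the local description of $G$ along $\Gamma$, this tree still lies over $\infty$. The horizontal component has degree $h'>0$. By \eqref{eq:boundaryG}, it meets $\PP^1\times\uD$ at most over $\infty$. Thus
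\[
\psi(\xi)\in A\cap Q\cap\ell^{-1}(0).
\]
This point specializes to $g$, so it lies in $W$ by the choice of $g$. Therefore $g$ lies in the closure of $A\cap W$. As $g$ ranges over a dense open subset of $W$, the set $A\cap W$ is dense.

\medskip\noindent
{\bf Step 4. Count degrees.}
Choose $g$ general in $W$. Then $g\in A$ by Step 3. The stable limit in Step 2 now has no tree over a finite point, and $C'=C_0$ is the graph of a log rational curve through $x$. This curve is free by Lemma \ref{lem:free}(1). The tree $\Gamma$ is not contracted, since $h'<h$. By Lemma \ref{lem:free}(2) and \eqref{eq:dimW},
\[
-K_X\cdot C'\ge\dim W\ge e-\nu.
\]
Hence $-K_X\cdot\Gamma\le\nu$. Projecting to $\uX$ finishes the proof. \qed

\subsection{Consequences and sharpness}

\begin{corollary}
Let $X$ be a projective log smooth variety of dimension $n$, and $H$ an ample divisor on $\uX$. Let $f$ have minimal $H$-degree among free log rational curves. Then $-K_X\cdot f\le n$ if $f$ is an $\A^1$-curve, and $-K_X\cdot f\le n+1$ otherwise.
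\end{corollary}

\begin{proof}
Otherwise the curve $C'$ of Theorem \ref{thm:break} would have smaller $H$-degree.
\end{proof}

\begin{example}
Let $\uX=\PP^n$, with boundary either a hyperplane or empty. Then $\cO(-K_X)=\cO(\nu)$. Lines do not break, and every non-contracted tree has log anticanonical degree at least $\nu$. So neither bound in Theorem \ref{thm:break} can be lowered.
\end{example}

\begin{example}\label{ex:unbreakable}
Let $S$ be the blow-up of $\PP^2$ at nine very general points, and $L$ an ample line bundle on $S$. The surface $S$ has infinitely many conic bundle structures, so their fibers $R$ have unbounded $L$-degree. Let $V$ be the projective closure of the total space of $L$, with divisor at infinity $E$. View a smooth fiber $R$ as a curve in the zero section. Its normal bundle is $\cO\oplus\cO(L\cdot R)$. Thus it is free, of anticanonical degree $2+L\cdot R$.

Suppose that $R$ is numerically equivalent to $R_1+R_2$, with $R_1$ and $R_2$ free rational curves. Since $E\cdot R=0$ and $E\cdot R_i\ge0$, we have $E\cdot R_i=0$. So neither $R_i$ lies in a fiber of $V\to S$. Both project to free rational curves on $S$, each of anticanonical degree at least two. This contradicts $-K_S\cdot R=2$.

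Hence $V$ carries free rational curves of arbitrarily large anticanonical degree which do not break into two free curves.
\end{example}

\end{document}
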